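# Simple Mechanisms for Multi-item Auctions with Interdependent Values

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a seller with $m$ items and $n$ buyers whose values are interdependent: buyers hold independent private signals, and each buyer's value depends on everybody's signals. Can a simple mechanism approximate the optimal Bayesian revenue? For private values the answer is yes. For interdependent values, to our knowledge, such guarantees were known only for single-parameter buyers. We show that the best of three simple mechanisms is a $99$-approximation when valuations are subadditive over signals and each buyer's own contribution to her value is subadditive over independent items. No single-crossing or regularity condition is needed. For additive buyers whose value for an item is an arbitrary nonnegative function of the signals about that item, we determine the loss from running separate auctions behind an entry permit. It is at most $\ln n+7$, and it can be $\Omega(\log n)$ with only two items.

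Our starting point is the permit-selling idea that Cai and Zhao developed for a seller with private costs. A buyer pays for access before hidden information is revealed, and the benchmark ranks her items by what that access is worth to her. In our setting the hidden information belongs to her competitors.

## 1 Introduction

We study revenue maximization in multi-item auctions where a buyer does not know her own value. A firm bidding for drilling rights has surveyed each tract, but so have its rivals, and their findings matter to it. This is the interdependent values model of Milgrom and Weber [MW82]. Multi-item auctions with private values are a special case. Optimal mechanisms are already complex there, and a long line of work shows that simple ones earn a constant fraction of the optimal revenue [CHMS10, HN17, BILW14, Yao15, CDW16, RW15, CZ17, CCW23]. We ask whether this conclusion survives interdependence.

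In our model buyer $i$ observes one signal $s_{ij}$ for each item $j$, and all signals are independent. Her value $v_i(s,S)$ for a set $S$ depends on the whole profile $s$. We compete with the best Bayesian incentive compatible (BIC) mechanism.

**Two unsuccessful attempts.** (i) Replace each value by its expectation given the buyer's own signals, and use a private-value mechanism. This wastes what buyers know about each other. Suppose one uniformly random buyer among $2,\dots,n$ has value $1$ for an item, everyone else has value $0$, and only buyer 1 knows who it is. The reduction earns $1/(n-1)$, while asking buyer 1 earns $1$. (ii) Allocate efficiently and collect the buyers' surplus through entry fees, as in [Yao15, CDW16]. The following variant of an example in [EFFG18] shows that efficiency can be far out of reach.

**Example 1.** There is one item. Each $s_i\in\{0,1\}$ equals $1$ with probability $\varepsilon$, and $v_i=(1+s_i)\prod_{k\ne i}s_k$. Let $x_i(t)$ be the probability that $i$ wins when she reports $t$ and all others report $1$. Adding her two incentive constraints gives $x_i(1)\ge x_i(0)$, and feasibility gives $\sum_i x_i(1)\le1$. So every BIC mechanism has welfare at most $(1+\varepsilon)\varepsilon^{n-1}$. The efficient welfare is at least $n(1-\varepsilon)\varepsilon^{n-1}$.

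We therefore need to use the buyers' information without relying on an efficient auction. We turn to the permits of Cai and Zhao [CZ19]. Their seller sells the right to buy before revealing her costs, so a buyer values that right by averaging over what she does not know. The same averaging applies to competitors' signals. We use the following mechanisms.

- **Random sampling:** ask a random half of the buyers for their signals, and make take-it-or-leave-it offers to the others.
- **Sequential pricing:** visit the buyers in turn and let each buy at most one item at posted prices.
- **Permit bundling:** charge each buyer one fee for admission to a collection of single-item auctions.

Our main result concerns valuations that are *subadditive over signals*. This is weaker than submodularity over signals [EFFGK19], a standard assumption in the recent literature on welfare. A buyer's *own valuation* is her value when all other signals are set to a baseline. Section 2 has the definitions.

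**Theorem 1.** *Suppose the valuations are subadditive over signals and every own valuation is subadditive over independent items. Then the best of random sampling, sequential pricing, and permit bundling on simultaneous first-price auctions is a $99$-approximation to the optimal revenue.*

We then remove all assumptions on how signals combine, for additive buyers.

**Theorem 2.** *Suppose the buyers are additive, and each value for item $j$ is an arbitrary nonnegative function of the signals about $j$. Then the better of separate single-item auctions and permit bundling on such auctions is an $(\ln n+7)$-approximation.*

**Theorem 3.** *In the setting of Theorem 2, for every large $n$ there is an instance with two items in which all of these mechanisms lose a factor $\Omega(\log n)$.*

In contrast, with private values, selling two independent items separately loses a factor of at most $2$ [HN17].

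### 1.1 Proof Sketch and Techniques

For Theorem 1 we split the optimal revenue into three terms: Favorite, Non-Favorite and Outside. The last is the welfare that buyers derive from other buyers' signals, and random sampling extracts it. It also absorbs the errors we make when we treat values as private. To control those errors we halve the seller's margins, so that any revenue lost when a buyer changes her choice is covered by her outside value for the new choice.

Following [CZ19], a buyer's favorite item is the one whose permit is worth the most to her. The value of a set of permits is subadditive over independent items, so one fee extracts a constant fraction of the value of the remaining permits.

For Theorem 2 we build the single-item auctions out of the optimal mechanism itself. The permit bundle collects their surplus, apart from a tail that costs a factor $\ln n$.

For Theorem 3 we show that competition can impose an arbitrary table of capacities on what each type receives. We choose capacities under which serving any type raises the rent of all higher types. A two-item mechanism can recover these rents, but separate auctions cannot.

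### 1.2 Our Contributions

- We extend the constant-factor revenue guarantee for subadditive buyers from private to interdependent values.
- We find the tight order, $\Theta(\log n)$, of the loss from separate auctions with a permit under arbitrary interdependence.
- We give a reduction from one-buyer problems with type-dependent capacities to auctions with interdependent values.

### 1.3 Our Model vs. Private Costs

In [CZ19] the hidden information belongs to a seller who commits to using it honestly. Here it belongs to strategic buyers. A false report changes what the other buyers win, and the true signal changes what those items are worth to them. In two of our mechanisms some buyers supply information while receiving nothing. They are indifferent among their messages, and we select the equilibrium in which they behave as intended. We make no claims about running time.

### 1.4 Related Work

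For private values, constant approximations are known for unit-demand [CHMS10], additive [BILW14, Yao15, CDW16] and XOS buyers [CZ17]. The work closest to Theorem 1 is by Cai, Chen and Wu [CCW23]. They obtain a constant for subadditive buyers from simultaneous auctions with entry fees and from posted prices, and Section 5.3 follows their use of the equilibrium surplus. Recent work sharpens the picture for one additive buyer with private values, giving a $2.5$-approximation by simple mechanisms [GH26] and near-optimal menus of linear size [LSX26].

For interdependent values, multi-dimensional signals generally rule out efficiency [JM01]. Roughgarden and Talgam-Cohen [RT16] and Chawla, Fu and Karlin [CFK14] give optimal and approximately optimal ex-post mechanisms for single-parameter buyers under single-crossing conditions. Unlike us, they allow correlated signals. Eden et al. [EFFGK19] approximate welfare without single crossing, and our sampling argument is theirs.

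We also borrow price discounting [BBHM08, RW15], balanced prices [FGL15], a bidding deviation from [FFGL13], marginal mechanisms [HN17], the core-tail decomposition [LY13], the retention of bids from non-entrants [DFLSV20], and a rationing step from [Ala14].

## 2 Preliminaries

Buyer $i\in[n]$ observes $s_i=(s_{i1},\dots,s_{im})$. The $nm$ coordinates are independent, with known distributions of finite support. The functions $v_i(s,S)\ge0$ are public, and $v_i(s,\emptyset)=0$. Buyers are risk neutral and quasi-linear.

A direct mechanism maps reports to random disjoint sets $X_1,\dots,X_n$ and to payments. It is BIC if truthful reporting is a Bayes–Nash equilibrium. It is interim individually rational (IR) if every type then has nonnegative expected utility. $\mathrm{OPT}$ is the largest revenue of a BIC and IR mechanism. Indirect mechanisms are evaluated at a specified equilibrium.

**Definition 1 [RW15].** A function $g(s_i,S)$ with $g(s_i,\emptyset)=0$ is *subadditive over independent items* if it is monotone and subadditive in $S$ and depends only on the coordinates $s_{ij}$ with $j\in S$.

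**Definition 2.** Give each buyer a baseline signal, which need not be in her support. For $A\subseteq[n]$, let $s_A$ be the profile $s$ with the signals of buyers outside $A$ set to their baselines. The valuations are *subadditive over signals* if, for all $i,s,S,A,B$,
$$v_i(s_A,S)\le v_i(s_{A\cup B},S)\le v_i(s_A,S)+v_i(s_B,S).$$

Define the *own valuation* $w_i(s_i,S)=v_i(s_{\{i\}},S)$ and the *outside valuation* $e_i(s_{-i},S)=v_i(s_{[n]\setminus\{i\}},S)$. Then
$$w_i\le v_i\le w_i+e_i.\tag{1}$$
Private values correspond to $e_i=0$. We place no restriction on how $e_i$ depends on $S$. We write $V_{ij}=w_i(s_i,\{j\})$.

**Definition 3.** Buyers are *additive with item signals* if $v_i(s,S)=\sum_{j\in S}v_{ij}(s_{1j},\dots,s_{nj})$ for nonnegative functions $v_{ij}$.

We need two facts about independent random variables.

**Lemma 1 ([CZ17], from [Sch03]).** *Let $g$ be subadditive over independent items, with $g(s_i,\{j\})\le\tau$ for all $s_i,j$. If $a$ is a median of $g(s_i,[m])$, then $\mathbb E[g(s_i,[m])]\le2a+\frac52\tau$.*

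The cited statement assumes that $g$ is $\tau$-Lipschitz. This follows from the bound on singletons by monotonicity and subadditivity.

**Lemma 2.** *Let $Y_1,\dots,Y_m\ge0$ be independent, with $\sum_j\Pr[Y_j>t]\le\min\{q,r/t\}$ for all $t>0$. Then $\mathbb E[\sum_jY_j-\max_jY_j]\le qr$.*

*Proof.* The quantity in the expectation is at most $\sum_{j<k}\min\{Y_j,Y_k\}$. By independence, this sum has mean at most $\frac12\int_0^\infty\min\{q,r/t\}^2\,dt=qr$. ∎

### 2.1 Our Mechanisms

**Random sampling.** Put each buyer in a set $A$ independently with probability $1/2$. Buyers in $A$ report their signals, and neither receive nor pay anything. Choose disjoint sets maximizing $\sum_{i\notin A}v_i(s_A,X_i)$, and offer $X_i$ to each $i\notin A$ at price $v_i(s_A,X_i)$. By Definition 2, truthful reporting and accepting form an equilibrium. We call its revenue $\mathrm{RS}$.

**Sequential pricing.** Buyers arrive in the order $1,\dots,n$. When a buyer arrives, the seller draws item prices for her and shows her the unsold items. She buys at most one, maximizing her posterior expected utility. Later buyers cannot affect her payoff, so these best responses form an equilibrium. We call the best such revenue $\mathrm{SP}$.

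**Permit bundling.** Start from a *second stage*: a selling game with nonnegative payments, together with an equilibrium having interim utilities $U_i(s_i)\ge0$. Each buyer first decides privately whether to pay a fee $\delta_i$ for a permit covering all items. Everybody then plays the second stage. A buyer without the permit pays nothing, and whatever she wins is withheld.

A permit holder's payoff does not depend on who else holds a permit. So it is an equilibrium to buy exactly when $U_i(s_i)\ge\delta_i$, and to play the second stage as before. Let
$$B_i=\max_{\delta\ge0}\ \delta\cdot\Pr[U_i(s_i)\ge\delta].$$
Optimal fees earn at least $\sum_iB_i$. They also earn at least the revenue of the second stage, since zero fees are allowed.

We use two kinds of second stage.

- *Simultaneous first-price auctions.* Bids lie in $\{0,\kappa,2\kappa,\dots,b_{\max}\}$, where $b_{\max}>n\max_{i,s,S}v_i(s,S)$. A zero bid never wins, and ties are broken uniformly and independently. The game is finite, so it has a mixed equilibrium. Fix any one, and let $\mathrm{PB}^{\rm FP}$ be the revenue with optimal fees.
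- *Separate auctions* (under Definition 3). Each item is sold by its own BIC and IR auction with nonnegative payments. Let $\mathrm{PB}^{\rm sep}$ be the best revenue over these auctions and fees.

Finally, $\mathrm{SRev}$ is the sum over items of the optimal single-item revenue.

## 3 Paper Organization

Section 4 derives a benchmark for each of our two settings. Section 5 bounds the first benchmark term by term and proves Theorem 1. Section 6 bounds the second and proves Theorem 2. Section 7 proves Theorem 3, using a reduction whose proof is in Appendix A.

## 4 Benchmark for the Maximum Revenue

Fix a BIC and IR mechanism $M$, with allocation $X$ and interim payments $p_i(s_i)$.

### 4.1 Valuations Subadditive over Signals

Assume the hypotheses of Theorem 1. Let $J_i(s_i)\in[m]$ be any rule naming a favorite item. We choose it in Section 5.3. Define
$$\text{Non-Favorite}=\sum_i\mathbb E\big[w_i(s_i,X_i\setminus\{J_i\})\big],\qquad \text{Outside}=\mathbb E\Big[\max_{S_1,\dots,S_n\text{ disjoint}}\sum_ie_i(s_{-i},S_i)\Big].$$

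**Theorem 4.** *There are random prices $\theta_{ij}\in[0,\infty]$, independent of each other and of the signals, with the following properties. The probabilities $q_{ij}=\Pr[V_{ij}\ge\theta_{ij}]$ satisfy $\sum_iq_{ij}\le\frac12$ and $\sum_jq_{ij}\le\frac12$. Moreover, with $\text{Favorite}=\sum_{i,j}\mathbb E[\theta_{ij}\mathbf 1\{V_{ij}\ge\theta_{ij}\}]$,*
$$\mathrm{Rev}(M)\le2\cdot\text{Favorite}+2\cdot\text{Non-Favorite}+2\cdot\text{Outside}.$$

*Proof.* Fix $i$ and $j$, and write $V=V_{ij}$. For a type $s_i$, let
$$x(s_i)=\Pr[j\in X_i\mid s_i],\qquad\eta(s_i)=\mathbb E\big[w_i(s_i,X_i\setminus\{j\})+e_i(s_{-i},X_i)\mid s_i\big].$$
By (1) and subadditivity, her value from reporting truthfully is at most $x(s_i)V+\eta(s_i)$. By (1) and monotonicity, her value from reporting $s_i'$ is at least $x(s_i')V$.

Fix a notional cost $c\ge0$, and define the margin $\pi(s_i)=p_i(s_i)-c\,x(s_i)$. BIC and IR give
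$$(V-c)\,x(s_i)-\pi(s_i)+\eta(s_i)\ \ge\ (V-c)\,x'-\pi'\tag{2}$$
whenever $(x',\pi')$ is $(0,0)$ or belongs to some report.

Now consider a one-item menu for a buyer with private value $V$. For each such pair with $\pi'\ge0$, it offers probability $x'$ at price $cx'+\pi'/2$. Let $(x^*,\pi^*)$ be the pair she selects, as a function of $V$. If $\pi(s_i)\ge0$, then
$$(V-c)\,x^*-\pi^*/2\ \ge\ (V-c)\,x(s_i)-\pi(s_i)/2.$$
Adding (2) with $(x',\pi')=(x^*,\pi^*)$ gives $\pi^*/2\ge\pi(s_i)/2-\eta(s_i)$. This also holds when $\pi(s_i)<0$, because $\pi^*\ge0$.

For a seller with cost $c$, this menu has profit $\mathbb E[\pi^*/2]$. By Myerson's theorem [Mye81], the profit is at most
$$\Pi(c)=\max_\theta\,(\theta-c)\Pr[V\ge\theta],$$
where $\theta$ ranges over the support of $V$ and $\infty$, the latter contributing $0$. Put $y_{ij}=\Pr[j\in X_i,\ J_i=j]$. Since $\pi^*\ge0$, we may restrict to the event $J_i=j$ and obtain
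$$\mathbb E\big[(p_i/2-\eta)\mathbf 1\{J_i=j\}\big]\le c\,y_{ij}/2+\Pi(c)\qquad\text{for all }c\ge0.$$

By linear programming duality, the minimum of the right side over $c\ge0$ is the largest revenue of a random price that sells with probability at most $y_{ij}/2$. Let $\theta_{ij}$ be that price. Summing over $i,j$ proves the revenue bound. Feasibility of $M$ gives $\sum_iy_{ij}\le1$, and uniqueness of the favorite gives $\sum_jy_{ij}\le1$. ∎

### 4.2 Additive Buyers with Item Signals

Now assume Definition 3. Let $a_{ij}(t,r)\ge0$ be buyer $i$'s interim value from item $j$ in $M$ when her true signal about $j$ is $t$ and her full report is $r$. Define
$$u_i(s_i)=\sum_ja_{ij}(s_{ij},s_i)-p_i(s_i),\qquad u_i^{-j}(s_{i,-j})=\max\Big\{0,\ \max_r\Big[\sum_{k\ne j}a_{ik}(s_{ik},r)-p_i(r)\Big]\Big\}.$$
The second quantity is what she could obtain if item $j$ were worthless to her. Set
$$h_{ij}(s_i)=u_i(s_i)-u_i^{-j}(s_{i,-j}),\qquad\pi_{ij}(s_i)=a_{ij}(s_{ij},s_i)-h_{ij}(s_i).$$
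BIC and IR imply $h_{ij}\ge0$. Clearly $h_{ij}\le u_i$. Taking $r=s_i$ shows that $\pi_{ij}\ge0$.

The *marginal auction* $M_j$ collects the signals about item $j$ and secretly draws fresh signals for all other items. On the combined profile, it allocates $j$ as $M$ would and charges each buyer $\pi_{ij}$.

**Lemma 3.** *$M_j$ is BIC and IR, with interim utilities $Y_{ij}=\mathbb E[h_{ij}\mid s_{ij}]$. Moreover,*
$$\mathrm{Rev}(M)\le\mathrm{SRev}+\sum_i\mathbb E\Big[\sum_jh_{ij}-u_i\Big].$$

*Proof.* Fix buyer $i$'s simulated signals $s_{i,-j}$. Suppose she has signal $t$ and reports $t'$, and let $r=(t',s_{i,-j})$. The others' combined signals have their original distribution, so her expected utility is
$$a_{ij}(t,r)-\pi_{ij}(r)=\Big[a_{ij}(t,r)+\sum_{k\ne j}a_{ik}(s_{ik},r)-p_i(r)\Big]-u_i^{-j}(s_{i,-j}).$$
The bracket is the utility of type $(t,s_{i,-j})$ from reporting $r$ in $M$. It is maximized at $t'=t$, where the whole expression equals $h_{ij}\ge0$.

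Finally, $p_i=\sum_j\pi_{ij}+\sum_jh_{ij}-u_i$, and $\sum_i\mathbb E[\pi_{ij}]$ is the revenue of $M_j$. ∎

## 5 Subadditive Buyers

This section proves the following bound.

**Theorem 5.** *Under the hypotheses of Theorem 1,*
$$\mathrm{OPT}\le44\cdot\mathrm{RS}+9\cdot\mathrm{SP}+44\cdot\mathrm{PB}^{\rm FP}+4m\kappa.$$

If $\mathrm{OPT}>0$, any bid increment $\kappa\le\mathrm{OPT}/(200m)$ gives Theorem 1, since $97/0.98<99$.

### 5.1 Bounding Outside

**Lemma 4.** $\text{Outside}\le4\cdot\mathrm{RS}$.

*Proof.* Fix $s$, and let $(S_i)$ attain the maximum in the definition of Outside. Random sampling earns at least $\sum_{i\notin A}v_i(s_A,S_i)$.

Each $i$ lies outside $A$ with probability $1/2$. Given this, $A$ and $A'=[n]\setminus(A\cup\{i\})$ have the same distribution. Also $v_i(s_A,S_i)+v_i(s_{A'},S_i)\ge e_i(s_{-i},S_i)$. So buyer $i$ contributes at least $e_i(s_{-i},S_i)/4$ in expectation. ∎

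### 5.2 Bounding Favorite

Posting the prices $\theta_{ij}$ directly may fail. Other buyers' information can lead a buyer to take a cheap item, which also denies that item to later buyers. We address the first problem with a discount and the second with a price floor.

**Lemma 5.** $\text{Favorite}\le\frac92(\mathrm{SP}+\text{Outside})$.

*Proof.* Let $Z_j=\sum_i\mathbb E[\theta_{ij}\mathbf 1\{V_{ij}\ge\theta_{ij}\}]$ and $c_j=2Z_j/9$. When buyer $i$ arrives, draw her $\theta_{ij}$'s. Offer her each unsold item with $c_j\le\theta_{ij}<\infty$ at price $c_j+\mu_{ij}$, where the margin is $\mu_{ij}=(\theta_{ij}-c_j)/2$.

Let $\hat e_{ij}$ be the expectation of $e_i(s_{-i},\{j\})$ given her information. By (1), her posterior value for $j$ lies in $[V_{ij},V_{ij}+\hat e_{ij}]$. Let $k$ be her choice. If she buys nothing, take every quantity indexed by $k$ to be zero.

Consider the event that $j$ is offered and is the only item in $[m]$ with $V_{ij}\ge\theta_{ij}$. On this event we claim that
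$$\mu_{ik}+\hat e_{ik}\ge\mu_{ij}.\tag{3}$$
This is clear if $k=j$. Otherwise, optimality of her choice gives
$$(V_{ik}-\theta_{ik})+\mu_{ik}+\hat e_{ik}\ \ge\ (V_{ij}-\theta_{ij})+\mu_{ij},$$
and $V_{ik}-\theta_{ik}\le0\le V_{ij}-\theta_{ij}$. So (3) holds.

Let $\alpha_j$ be the probability that $j$ is never sold. Item $j$ is unsold when $i$ arrives with probability at least $\alpha_j$, independently of her signals and prices. With probability at least $1/2$, independently of $(V_{ij},\theta_{ij})$, every other item has value below its $\theta$. The events in (3) are disjoint for different $j$, and the left side of (3) is always nonnegative. Hence
$$\sum_i\mathbb E[\mu_{ik}+\hat e_{ik}]\ \ge\ \sum_j\frac{\alpha_j}4\sum_i\mathbb E\big[(\theta_{ij}-c_j)^+\mathbf 1\{V_{ij}\ge\theta_{ij}\}\big]\ \ge\ \sum_j\frac{\alpha_j}4\Big(Z_j-\frac{c_j}2\Big)=\sum_j\alpha_jc_j.$$

By the tower property, $\sum_i\mathbb E[\hat e_{ik}]$ is the expected outside value of a feasible allocation, so it is at most Outside. The revenue equals $\sum_j(1-\alpha_j)c_j$ plus the expected margins. It is therefore at least
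$$\sum_jc_j-\text{Outside}=\tfrac29\cdot\text{Favorite}-\text{Outside}.\qquad∎$$

### 5.3 Bounding Non-Favorite

Consider the fixed equilibrium of the first-price auctions. Let $Q_j$ be the expected highest bid on item $j$, so that $\sum_jQ_j\le\mathrm{PB}^{\rm FP}$. Nobody bids $b_{\max}$ in equilibrium. Such a bid wins with probability at least $1/n$, and so gives negative utility.

**Definition 4.** The *permit valuation* $\bar v_i(s_i,S)$ is the maximum, over bid vectors that are zero outside $S$, of
$$\mathbb E\big[w_i(s_i,\text{items won})-\text{payment}\big]$$
against the others' equilibrium bids. The favorite $J_i(s_i)$ is the smallest index maximizing $\bar v_i(s_i,\{j\})$.

The permit valuation uses $w_i$, while the opposing bids come from the equilibrium for the true valuations. This lets it keep the structure of $w_i$ while remaining a lower bound on the buyer's true utility.

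**Lemma 6.** *The function $\bar v_i$ is subadditive over independent items, and $U_i(s_i)\ge\bar v_i(s_i,[m])$. Moreover, for all $s_i$ and $S$,*
$$w_i(s_i,S)\le2\bar v_i(s_i,S)+2\sum_{j\in S}(Q_j+\kappa).$$

*Proof.* Monotonicity is immediate. The opposing bids are independent of $s_i$, so $\bar v_i(s_i,S)$ depends only on the coordinates in $S$. For subadditivity, split a bid vector on $S\cup S'$ into its restrictions to $S$ and to $S'\setminus S$. The items won and the payments split in the same way, and $w_i$ is subadditive. The bound on $U_i$ follows from $v_i\ge w_i$.

The last claim uses the deviation of [FFGL13]. Let $b$ be the vector of highest opposing bids, and let $b'$ be an independent copy. Bid $b_j'+\kappa$ on each $j\in S$. This wins at least the set $S_1=\{j\in S:b_j'\ge b_j\}$. The set $S_2=\{j\in S:b_j\ge b_j'\}$ has the same distribution, and $S_1\cup S_2=S$. Thus $\mathbb E[w_i(s_i,S_1)]\ge w_i(s_i,S)/2$. The expected payment is at most $\sum_{j\in S}(Q_j+\kappa)$. ∎

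**Lemma 7.** $\mathbb E[\bar v_i(s_i,[m]\setminus\{J_i\})]\le10B_i$.

*Proof.* Let $Y_j=\bar v_i(s_i,\{j\})$ and $\phi(t)=\sum_j\Pr[Y_j>t]$. Let $\tau=\min\{t\ge0:\phi(t)\le1\}$, and put $B'=\frac{e}{e-1}B_i$.

Since $U_i\ge\max_jY_j$, we have $t(1-e^{-\phi(t)})\le B_i$ for all $t>0$. Applying this below $\tau$ gives $\tau\le B'$. Applying it at $t\ge\tau$, where $1-e^{-\phi}\ge(1-1/e)\phi$, gives $\phi(t)\le B'/t$.

Let $C=\{j:Y_j\le\tau\}$ and $Y_j'=Y_j\mathbf 1\{Y_j>\tau\}$. Subadditivity gives
$$\bar v_i(s_i,[m]\setminus\{J_i\})\le\underbrace{\sum_jY_j'-\max_jY_j'}_{\text{Tail}}+\underbrace{\bar v_i(s_i,C)}_{\text{Core}}.$$

*Tail.* We have $\sum_j\Pr[Y_j'>t]=\phi(\max\{t,\tau\})\le\min\{1,B'/t\}$. By Lemma 2, the mean of Tail is at most $B'$.

*Core.* The function $S\mapsto\bar v_i(s_i,S\cap C)$ is subadditive over independent items, and its singleton values are at most $\tau$. Core is at most $U_i$, so its median is at most $2B_i$. By Lemma 1, its mean is at most $4B_i+\frac52B'$.

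The total is at most $4B_i+\frac72B'\le10B_i$. ∎

*Proof of Theorem 5.* Apply Lemma 6 to the disjoint sets $X_i\setminus\{J_i\}$, and then use Lemma 7:
$$\text{Non-Favorite}\le20\sum_iB_i+2\sum_jQ_j+2m\kappa\le22\cdot\mathrm{PB}^{\rm FP}+2m\kappa.$$
Theorem 4 and Lemma 5 now give
$$\mathrm{OPT}\le9\cdot\mathrm{SP}+11\cdot\text{Outside}+44\cdot\mathrm{PB}^{\rm FP}+4m\kappa.$$
Lemma 4 completes the proof. ∎

## 6 Additive Buyers with Arbitrary Interdependence

Theorem 2 follows from the next bound.

**Theorem 6.** *For additive buyers with item signals, $\mathrm{OPT}\le(\ln n+3)\cdot\mathrm{SRev}+4\cdot\mathrm{PB}^{\rm sep}$.*

Take the marginal auctions of Lemma 3 as the second stage. Then $U_i=\sum_jY_{ij}$, a sum of independent terms. Let
$$r_i=\sum_j\max_t\,t\Pr[Y_{ij}\ge t].$$
Charging each buyer a separate fee for each $M_j$ is a way to sell the items separately. Hence $\sum_ir_i\le\mathrm{SRev}$.

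Let $T_i=\{j:Y_{ij}>nr_i\}$. Then $\sum_j\Pr[j\in T_i]\le1/n$. Since $u_i\ge\max_jh_{ij}$,
$$\sum_jh_{ij}-u_i\le\underbrace{\sum_{j\in T_i}h_{ij}-\max_{j\in T_i}h_{ij}}_{\text{Tail}_i}+\underbrace{\sum_{j\notin T_i}h_{ij}}_{\text{Core}_i},\tag{4}$$
where an empty maximum is zero.

### 6.1 Bounding Tail

**Lemma 8.** $\sum_i\mathbb E[\text{Tail}_i]\le\mathrm{SRev}$.

*Proof.* Let $W_{ij}=\mathbb E[v_{ij}\mid s_{ij}]$, so that $h_{ij}\le a_{ij}(s_{ij},s_i)\le W_{ij}$. Offering each item to buyer $i$ alone at price $t$ shows that $\sum_j\Pr[W_{ij}>t]\le\mathrm{SRev}/t$.

The sum minus the maximum is nondecreasing in each argument. So we may replace $h_{ij}\mathbf 1\{j\in T_i\}$ by $W_{ij}\mathbf 1\{j\in T_i\}$. The latter depends only on $s_{ij}$, so these variables are independent across $j$. Lemma 2 with $q=1/n$ gives $\mathbb E[\text{Tail}_i]\le\mathrm{SRev}/n$. ∎

### 6.2 Bounding Core

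**Lemma 9.** $\mathbb E[\text{Core}_i]\le(\ln n+1)\,r_i+4B_i$.

*Proof.* If $r_i=0$, every $Y_{ij}$ is zero and the claim is trivial. Otherwise let $G=\sum_j\min\{Y_{ij},r_i\}$. Membership of $j$ in $T_i$ depends only on $s_{ij}$, so
$$\mathbb E[\text{Core}_i]\le\sum_j\mathbb E[\min\{Y_{ij},nr_i\}]\le\mathbb E[G]+\int_{r_i}^{nr_i}\frac{r_i}t\,dt=\mathbb E[G]+r_i\ln n.$$

We have $\mathrm{Var}(G)\le r_i\mathbb E[G]$, and a median is within one standard deviation of the mean. So any median $a$ of $G$ satisfies
$$a\ge\mathbb E[G]-\sqrt{r_i\mathbb E[G]}\ge(\mathbb E[G]-r_i)/2.$$
Since $G\le U_i$, also $a\le2B_i$. Therefore $\mathbb E[G]\le4B_i+r_i$. ∎

*Proof of Theorem 6.* Combine Lemma 3, inequality (4), and Lemmas 8 and 9 with $\sum_ir_i\le\mathrm{SRev}$ and $\sum_iB_i\le\mathrm{PB}^{\rm sep}$. ∎

## 7 A Matching Lower Bound

With two items, $\mathrm{PB}^{\rm sep}\le3\cdot\mathrm{SRev}$. Indeed, the second-stage payments total at most $\mathrm{SRev}$. A buyer who pays the fee $\delta_i$ would pay $\delta_i/2$ for at least one of the two auctions, so the fees total at most $2\cdot\mathrm{SRev}$. It therefore suffices to separate $\mathrm{OPT}$ from $\mathrm{SRev}$.

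### 7.1 One Buyer with Capacities

A *capacitated instance* consists of:

- a finite signal set $\Sigma$ with a distribution of full support;
- a finite set $O$ of states, and values $a(\sigma,o)\ge0$;
- two *null* signals in $\Sigma$, whose values are all zero;
- a positive integer $K(\sigma,o)$ for each non-null $\sigma$ and each $o$.

One buyer draws an independent signal $\sigma_j$ for each item. A *plan* assigns to each report a price and amounts $x_j(o)\in[0,1]$. The buyer's value is $\sum_{j,o}a(\sigma_j,o)x_j(o)$. A plan is *admissible* if it is truthful, IR, and satisfies
$$\mathbb E[x_j(o)\mid\sigma_j=\sigma]\le1/K(\sigma,o)\qquad\text{for all }j,\ o\text{ and non-null }\sigma.$$

**Lemma 10.** *For every $n\ge1+2|O|+|\Sigma|\max K$, there is an auction with two items and $n$ additive buyers with item signals such that:*

1. *if an admissible two-item plan earns $R$ and gives nothing on any item with a null signal, then $\mathrm{OPT}\ge nR/2$;*
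2. *if every admissible one-item plan earns at most $R'$, then $\mathrm{SRev}\le2nR'$.*

### 7.2 The Instance

Fix an integer $L\ge2$, and set
$$\gamma=\frac1L,\quad N=L^2,\quad y_t=(1+\gamma)^t,\quad H=y_{N+2},\quad\mu=\frac L{2y_N},\quad\frac1\varepsilon=\Big\lceil\frac{3N(N+1)H}\mu\Big\rceil.$$
Since $y_N\ge2^L$, we have $\mu\le1/4$.

For each $t\in[N]$ there are three states $A_t,D_t,E_t$ and two signals.

- The *common* signal $g_t$ has probability $f_t=\gamma/(2y_t)$. It values $A_t$ at $(1+\gamma)y_t$, every $D_u$ with $u<t$ at $y_t$, and $E_t$ at $H$.
- The *rare* signal $\ell_t$ has probability $\varepsilon/N$. It values $A_t$ at $(1+2\gamma)y_t$ and $D_t$ at $(1+\gamma)y_t$.

All other values are zero, and no value exceeds $H$. Since $\sum_tf_t<1/2$, positive probability remains for the two null signals. Set $K(g_t,A_t)=K(\ell_t,D_t)=\lfloor1/\mu\rfloor$, which gives these pairs a capacity between $\mu$ and $2\mu$. All other pairs have capacity $\varepsilon$.

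Here is the intuition. Serving $g_t$ creates a rent for $\ell_t$. The capacities force the seller to deliver that rent through $D_t$, which every higher common signal also wants. With two items, she can restrict access to $D_t$ by tying it to an expensive state of the other item.

**Lemma 11.** *Some admissible two-item plan earns at least $\mu L/2$ and gives nothing on items with null signals.*

*Proof.* Put $F_{tu}=y_ty_u/y_N$. Offer the following options for all $t,u\in[N]$.

| Option | Item 1 | Item 2 | Price | Intended for |
|---|---|---|---|---|
| $P_{tu}$ | $y_u/y_N$ of $A_t$ | $y_t/y_N$ of $A_u$ | $(1+2\gamma)F_{tu}$ | $(g_t,g_u)$ and $(\ell_t,\ell_u)$ |
| $P'_{tu}$ | $y_u/y_N$ of $D_t$ | $1$ of $E_u$ | $H$ | $(\ell_t,g_u)$ |
| $P''_{tu}$ | $1$ of $E_t$ | $y_t/y_N$ of $D_u$ | $H$ | $(g_t,\ell_u)$ |

Types with a null signal receive and pay nothing.

Option $P_{tu}$ gives positive utility only to types in $\{g_t,\ell_t\}\times\{g_u,\ell_u\}$. That utility is $F_{tu}$, $(1+\gamma)F_{tu}$ or $(1+2\gamma)F_{tu}$, according as zero, one or two of the signals are rare.

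Option $P'_{tu}$ gives positive utility only if the second signal is $g_u$. In that case it gives $(1+\gamma)F_{tu}$ to $(\ell_t,g_u)$, at most $F_{t'u}$ to $(g_{t'},g_u)$, and zero to all other types. Option $P''_{tu}$ is symmetric. Hence every type weakly prefers its intended outcome, and the plan is truthful and IR.

The pairs $(g_t,A_t)$ and $(\ell_t,D_t)$ each use an expected amount $\sum_uf_uy_u/y_N=\mu$. The pairs $(g_t,E_t)$ and $(\ell_t,A_t)$ are used only when the other signal is rare, which has probability $\varepsilon$. No other pair is used, so the capacities hold. The revenue is at least
$$\sum_{t,u}f_tf_uF_{tu}=(L/2)^2/y_N=\mu L/2.\qquad∎$$

**Lemma 12.** *Every admissible one-item plan earns at most $4\mu$.*

*Proof.* Write $p(\sigma)$ for the price and $R(\sigma)$ for the utility of signal $\sigma$. We may assume $p\ge0$. Otherwise raise all prices equally until the smallest is zero. This preserves truthfulness, and it preserves IR because values are nonnegative.

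Let $x_t$ be the amount of $A_t$ given to $g_t$, and let $x_t'$ be the amount of $D_t$ given to $\ell_t$. Both are at most $2\mu$. A signal values at most $N+1$ states. So all remaining amounts add at most
$$\xi=(N+1)H\varepsilon\le\mu/(3N)$$
to its value from truthful reporting.

Since $\ell_t$ can report $g_t$,
$$R(\ell_t)\ge(1+2\gamma)y_tx_t-p(g_t)\ge R(g_t)+\gamma y_tx_t-\xi.\tag{5}$$
Define $z_t=x_t'-p(\ell_t)/y_{t+1}$. Then $z_t\le2\mu$ and $y_{t+1}z_t\ge R(\ell_t)-\xi$.

Define also $\lambda_t=R(g_t)/y_t$. For $u>t$, signal $g_u$ can report $\ell_t$, so
$$\lambda_u\ge x_t'-p(\ell_t)/y_u\ge z_t.$$
Thus $\rho_t=\max\{0,z_1,\dots,z_{t-1}\}$ is nondecreasing in $t$, lies in $[0,2\mu]$, and satisfies $\lambda_t\ge\rho_t$.

Dividing (5) by $y_t\ge1$ gives
$$(1+\gamma)\rho_{t+1}\ge(1+\gamma)z_t\ge\lambda_t+\gamma x_t-2\xi.$$
Subtracting $(1+\gamma)\lambda_t$ and using $\lambda_t\ge\rho_t$, we get
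$$\gamma(x_t-\lambda_t)\le(1+\gamma)(\rho_{t+1}-\rho_t)+2\xi.\tag{6}$$

Next, $p(g_t)\le(1+\gamma)y_tx_t+\xi-R(g_t)$, and so
$$f_t\,p(g_t)\le\tfrac12\big[\gamma(x_t-\lambda_t)+\gamma^2x_t+\gamma\xi\big].$$
Sum over $t$, using (6), $\gamma^2N=1$ and $\gamma\le1/2$. The sum telescopes, and the common signals contribute at most
$$\tfrac12\big[3\mu+2\mu+\tfrac52N\xi\big]\le3\mu.$$
The rare signals contribute at most $2H\varepsilon\le\mu$, and the null signals contribute nothing. ∎

*Proof of Theorem 3.* Lemmas 10–12 give $\mathrm{OPT}\ge n\mu L/4$ and $\mathrm{SRev}\le8n\mu$. Hence $\mathrm{OPT}\ge\frac L{32}\mathrm{SRev}$. Since $y_N\le e^L$, Lemma 10 applies to all $n$ above a threshold of size $e^{O(L)}$. For a given $n$, take the largest permitted $L$, which is $\Omega(\log n)$. ∎

## A Missing Proof from Section 7

*Proof of Lemma 10.* Number the states $1,\dots,|O|$. For each state $o$, define a histogram $\nu_o$ of $n-1$ signals. It contains:

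- $K(\sigma,o)-1$ copies of each non-null signal $\sigma$;
- $2o$ copies of the first null signal;
- enough copies of the second null signal to reach $n-1$.

Write $\nu_o+\sigma$ for the histogram with one more copy of $\sigma$. This histogram determines $o$, through the count of the first null signal, and hence also determines $\sigma$.

Draw all $2n$ signals independently from the given distribution. Let $\omega_o>0$ be the probability that $n-1$ such signals have histogram $\nu_o$. If the other buyers' signals about item $j$ have histogram $\nu_o$, set
$$v_{ij}=a(s_{ij},o)/\omega_o.$$
If they match no $\nu_o$, set $v_{ij}=0$. Suppose a report wins item $j$ with probability $x(o)$ conditional on the histogram $\nu_o$. Its interim value for that item is then $\sum_oa(s_{ij},o)x(o)$.

*Part 1.* Each buyer reports both signals and pays half the price that the plan assigns to her report. Item $j$ is withheld unless the reports about it have histogram $\nu_o+\sigma$ for some $o$ and some non-null $\sigma$. In that case, exactly $K=K(\sigma,o)$ buyers report $\sigma$ about item $j$.

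Visit these $K$ buyers in index order. Let $\bar x=\mathbb E[x_j(o)\mid\sigma_j=\sigma]\le1/K$ and $\alpha_k=1-(k-1)\bar x/2\ge1/2$. If the item is still available, the $k$-th buyer receives it with probability $x_j(o)/(2\alpha_k)$, where $x_j(o)$ is the amount the plan assigns to her report.

The earlier buyers' signals about the other item are independent of all signals about $j$. By induction, averaging over those signals, the item is available to the $k$-th buyer with probability exactly $\alpha_k$. So, conditional on the others' signals about $j$ having histogram $\nu_o$, any report wins with probability exactly $x_j(o)/2$. Every interim utility, truthful or not, is therefore half of the corresponding utility in the plan. The auction is BIC and IR, and it earns $nR/2$.

*Part 2.* Take a BIC and IR auction for one item. Let $x_i(\sigma,o)$ be the probability that $i$ wins when she reports $\sigma$ and the others have histogram $\nu_o$. Average these probabilities, and the interim payments, over $i$. By linearity the result is a truthful and IR one-item plan, and it earns $1/n$ of the auction's revenue.

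It remains to check the capacities. Condition on the full histogram being $\nu_o+\sigma$, with $\sigma$ non-null. Each buyer then has signal $\sigma$ with probability $K(\sigma,o)/n$. At most one buyer wins, so
$$\frac{K(\sigma,o)}n\sum_ix_i(\sigma,o)\le1.$$
The averaged plan is thus admissible, and each item earns at most $nR'$. ∎
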